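# The Local Limit Theorem for Generic Random Walks on Simple Lie Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Bougerol's local limit theorem for generic finitely supported symmetric measures on every non-compact simple Lie group $G$. For each $q\ge2$ and each choice of weights, it holds on an open and dense subset of the $q$-tuples that generate a dense subgroup. For tuples with algebraic entries we determine exactly when the spectral hypotheses of Kogler's local limit theorem are satisfied: the norm of the walk on $L^2(G)$ must exceed its exponential rate of return to proper algebraic subgroups. For dense free algebraic subgroups of $\mathrm{SL}_2(\mathbb R)$, the local limit theorem holds if and only if this norm exceeds Kesten's spectral radius. The generators need not be close to the identity, and the limit theorems hold on $G$ itself.

## 1. Introduction

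The local limit problem asks for the size and shape of the convolution powers $\mu^{*n}$ of a probability measure on a fixed compact part of a group. It has been solved without smoothness assumptions for abelian and compact groups [Sto65], [IK40], for Euclidean motions acting on $\mathbb R^d$ [Var15], and for symmetric finitely supported walks on hyperbolic groups [Lal93], [Gou14]. On non-compact simple Lie groups the basic result is due to Bougerol [Bou81], and it requires some power of $\mu$ to have an absolutely continuous part. We show that its conclusion holds for generic finitely supported symmetric measures.

Throughout, $G$ is a connected non-compact simple Lie group with finite center and $\lambda$ is its left regular representation. Put $\sigma=\sigma(\mu)=\|\lambda(\mu)\|$ and $\ell=2p+\operatorname{rank}_{\mathbb R}G$, where $p$ counts the positive indivisible roots. We call $\mu$ *non-degenerate* if its support generates a dense semigroup. A symmetric $\mu$ *satisfies the local limit theorem* if there is a continuous $\psi_0>0$ with $\mu*\psi_0=\psi_0*\mu=\sigma\psi_0$ such that
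$$\frac{n^{\ell/2}}{\sigma^n}\int f\,d\mu^{*n}\longrightarrow\int f\psi_0\,dm_G\qquad\text{for all }f\in C_c(G).\tag{1.1}$$
Whenever we prove (1.1), we also obtain the error term $O_{\mu,f}(n^{-1})$ for smooth $f$.

Kogler [Kog22] records the conjecture that (1.1) holds for every non-degenerate measure with finite second moment. Let $\rho_r$ be the spherical principal series and $S_r=\rho_r(\mu)$. He proves (1.1) for functions on the symmetric space when $S_0$ is quasicompact, and he obtains strong error terms when also $\sup_{|r|\ge1}\|S_r\|<\sigma$. His finitely supported examples come from [Bou12], [BISG17] and [BQ18]. In the main family, $\mu$ is Diophantine, lies in a very small ball around the identity, and has only very small atoms.

Our first theorem fixes the number of generators and their weights in advance. Let $\nu$ be a finitely supported symmetric probability measure whose support generates the free group $F_q$, where $q\ge2$. A tuple $\mathbf g\in G^q$ defines a homomorphism $u\mapsto u(\mathbf g)$ from $F_q$ to $G$, and we write $\mu_{\mathbf g}$ for the image of $\nu$. Let $\mathcal D_q\subset G^q$ be the non-empty open set of tuples that generate a dense subgroup.

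**Theorem 1.1** (Generic local limit theorem). *There is an open and dense subset $\mathcal U\subset\mathcal D_q$ such that $\mu_{\mathbf g}$ satisfies the local limit theorem for every $\mathbf g\in\mathcal U$.*

The proof goes through an exact criterion for algebraic measures. We call $\mu$ *algebraic* if it is finitely supported and, in some basis of $\mathfrak g$, all matrices $\mathrm{Ad}(g)$ with $g\in\operatorname{supp}\mu$ have algebraic entries. Let $B_1$ be the unit ball of $G$ and define
$$\tau(\mu)=\limsup_{n\to\infty}\Big(\sup_H\mu^{*n}(H\cap B_1)\Big)^{1/n},$$
where $H$ ranges over the proper algebraic subgroups of $G$. One always has $\tau\le\sigma$. We call $\mu$ *supercritical* if $\tau<\sigma$.

**Theorem 1.2** (Criterion for algebraic measures). *For a symmetric non-degenerate algebraic measure $\mu$, the following are equivalent.*

*(i) $\mu$ is supercritical.*

*(ii) $S_0$ is quasicompact and $\sup_{|r|\ge1}\|S_r\|<\sigma$.*

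*When they hold, $\mu$ satisfies the local limit theorem on $G$.*

The conclusion survives arbitrary small perturbations.

**Theorem 1.3** (Stability). *Let $\mu$ be as in Theorem 1.2 and supercritical. Every symmetric non-degenerate probability measure that is supported in a given compact set, and is close enough to $\mu$ in the weak topology, satisfies the local limit theorem.*

On $\mathrm{SL}_2(\mathbb R)$ the threshold $\tau$ is a classical invariant.

**Corollary 1.4.** *Let $\mu$ be a symmetric algebraic measure that generates a dense subgroup $\Gamma<\mathrm{SL}_2(\mathbb R)$. Then $\tau(\mu)$ equals Kesten's spectral radius $\|\lambda_\Gamma(\mu)\|$. If $\Gamma$ is free, or more generally word hyperbolic, then $\mu$ satisfies the local limit theorem if and only if $\|\lambda(\mu)\|>\|\lambda_\Gamma(\mu)\|$.*

For example, let $a=\sqrt2-1$ and let $\mu$ be uniform on $\left(\begin{smallmatrix}1&\pm a\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\\pm a&1\end{smallmatrix}\right)$. The group is dense by Jørgensen's inequality. It is free because the Galois conjugate of $a$ has modulus larger than $2$. Hence $\tau=\sqrt3/2$, while Jensen's inequality gives $\sigma\ge\langle S_01,1\rangle\ge(1+a^2/2)^{-1/2}>0.95$. So (1.1) holds for this pair of generators and for all pairs near it.

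Near the identity, no condition on the heights of the generators is needed.

**Corollary 1.5.** *For every $p_0>0$ there is an identity neighbourhood $U\subset G$ such that every symmetric non-degenerate algebraic measure supported in $U$, all of whose atoms have mass at least $p_0$, is supercritical.*

We do not prove the conjecture for all measures. We do not show that $\mathcal U$ has full measure, nor that every non-algebraic supercritical measure satisfies (1.1). We also do not address whether the case $\tau=\sigma$ occurs for non-degenerate measures.

Section 2 fixes notation and outlines the proofs, and Section 3 develops the localization tools. Section 4 deduces (1.1) from a weak spectral gap at high frequencies. Section 5 establishes this gap and proves Theorems 1.2 and 1.3. Section 6 proves Theorem 1.1 and the corollaries.

## 2. Notation and Outline

### 2.1. Notation

Fix an Iwasawa decomposition $G=KAN$. Let $X=G/K$, let $\Omega$ be the Furstenberg boundary, and let $d=\dim G$. The representation $\rho_0$ is the Koopman representation on $L^2(\Omega)$. For $r\in\mathfrak a^*$ we have $\rho_r(g)=e^{-ir(\mathsf h(g^{-1},\cdot))}\rho_0(g)$, where $\mathsf h$ is the Iwasawa cocycle. These representations are irreducible and tempered, that is, weakly contained in $\lambda$. Moreover $\|S_0\|=\sigma$.

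An algebraic subgroup of $G$ is the preimage of a real algebraic subgroup of the Zariski closure of $\mathrm{Ad}(G)$. We write $\mathcal A$ for the linear span of $\mathrm{Ad}(G)$.

The Killing form and the Cartan involution define an inner product on $\mathfrak g$, and hence a left-invariant metric on $G$. We write $|g|$ for the distance from $g$ to the identity and $B_R$ for the ball of radius $R$. Since $\mu^{*n}(B_R)m_G(B_1)\le\langle\lambda(\mu)^n1_{B_1},1_{B_{R+1}}\rangle$, we have
$$\mu^{*n}(B_R)\le Ce^{CR}\sigma^n.\tag{2.1}$$

Let $(X_i)$ be an orthonormal basis of $\mathfrak g$ and $\Delta=-\sum X_i^2$. In a unitary representation $\pi$, we measure frequency logarithmically by
$$L=\tfrac12\log(1+\pi(\Delta)),\qquad E_m=1_{[m,m+1)}(L),\qquad\|F\|_s^2=\sum_{m\ge0}(1+m)^{2s}\|E_mF\|^2.$$
Thus $\|e^LF\|^2=\|F\|^2+\sum\|\pi(X_i)F\|^2$. It follows that $\|e^L\pi(g)e^{-L}\|\le e^{C|g|}$, and therefore
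$$\|E_m\pi(g)E_{m'}\|\le Ce^{C|g|}e^{-|m-m'|}.\tag{2.2}$$

On $L^2(G)$, possibly with values in a Hilbert space, $L$ always refers to $\lambda$. It commutes with right translations. We write $\nabla f$ for the gradient along right translations, with components $\frac d{dt}f(x\exp tX_i)|_{t=0}$. On $B_R$ with $R\ge1$, the left and right gradients have the same length up to a factor $e^{CR}$.

In Sections 3 to 5.3 we assume that $\mu=\mu_1^{*2}$ with $\mu_1$ symmetric, and that $\operatorname{supp}\mu\subset B_{R_0}$. In a tempered representation put
$$D=\sigma-\pi(\mu),\qquad\mathcal E(F)=\langle DF,F\rangle.$$
Then $0\le D\le\sigma$. We fix a sufficiently small $\varepsilon=\varepsilon(G)>0$ and define the *gap at frequency $k$* by
$$v(k)=\inf\big\{\mathcal E(F):F\in L^2(G),\ \|F\|=1,\ F=1_{[k,(1+\varepsilon)k]}(L)F\big\}.$$
The positive constants $c,C$ depend on $G$ and $R_0$, and in Sections 4, 5.1 and 5.2 also on $\mu$. The constants in the expressions $e^{CR}$ and $C\varepsilon$ depend only on $G$, and not on $\varepsilon$.

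### 2.2. Outline of Proofs

Localizing in frequency or in space at scale $k$ costs only $O(k^{-2})$ in energy. For this reason a bound $v(k)\ge ck^{-\alpha}$ with $\alpha<2$ can replace quasicompactness in the proof of (1.1). This is Theorem 4.1.

For an algebraic measure we localize to a fixed ball, where $\sigma^{-n}\mu^{*n}$ has bounded mass. If $\tau<\sigma$, this rescaled measure does not concentrate near subgroups. Flattening then gives $v(k)\ge c$, with $c$ independent of the ball.

To leave the algebraic setting, we start from an approximate top eigenfunction of frequency $k$. A local tensor square turns it into one of frequency about $k/2$ and at most doubles its energy. Since $2<2^{3/2}$, the bound $v(k)\ge k^{-3/2}$ propagates from one bounded range of frequencies to all higher ones. It is therefore an open condition on $\mu$.

Finally, any tuple in $\mathcal D_q$ can be approximated by tuples that satisfy a relation. We show that breaking the relation generically leaves $\tau$ a definite distance below $\sigma$. Hence supercritical algebraic tuples are dense.

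### 2.3. Relation to Other Work

The Fourier-analytic scheme of Section 4 comes from [Bou81] and [Kog22]. Varjú [Var15] showed, for Euclidean motions, that a polylogarithmic gap can suffice for a local limit theorem. On compact groups such gaps were obtained by induction on scales in [Dol02] and [Var13]. Our induction step is different, and it is measured against $\sigma$ rather than against $1$. The localization formula and the weighted estimates adapt the IMS and Agmon arguments for Schrödinger operators [CFKS87]. Wave packets and the Moyal identity are standard tools [Fol89].

Sections 5.1 and 5.2 follow the Bourgain–Gamburd method [BG08], in the form developed in [dS15], [BdS16] and [BISG17]. What is new there is its application to the rescaled measures, which removes the need for closeness to the identity. For local spectral gap on $\mathrm{SL}_2(\mathbb R)$, Machado and Yifrach [MY26] recently replaced algebraicity by discreteness in a product group.

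Section 6 adapts Kesten's theorem on quotient groups [Kes59]. It relies on results of Glutsyuk [Glu11] and of Becker and Breuillard [BB25].

## 3. Preliminary Results

### 3.1. Localization in Frequency

We identify a bounded real function $\chi$ on $\mathbb N$ with the operator $\sum\chi(m)E_m$. Expanding both terms and using (2.2) gives
$$\big|\operatorname{Re}\langle DF,\chi^2F\rangle-\mathcal E(\chi F)\big|\le C\sum_{m,m'}(\chi(m)-\chi(m'))^2e^{-|m-m'|}\|E_mF\|^2.\tag{3.1}$$

**Lemma 3.1.** *Put $w(m)=\inf\{v(k):|k-m|\le2\varepsilon m\}$ for large $m$, and $w(m)=0$ otherwise. In every tempered representation,*
$$\mathcal E(F)\ge\sum_mw(m)\|E_mF\|^2-C\|F\|_{-1}^2.$$

*Proof.* Take a smooth $\phi$ supported in $[0,\varepsilon/4]$ with $\int\phi^2=1$, and put $\chi_t(m)=\phi(\log(1+m)-t)$. Then
$$\int\chi_t(m)^2dt=1,\qquad\int(\chi_t(m)-\chi_t(m'))^2dt\le C\log^2\frac{1+m}{1+m'}.$$
Integrating (3.1) over $t$ gives $\mathcal E(F)\ge\int\mathcal E(\chi_tF)\,dt-C\|F\|_{-1}^2$.

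For large $t$, the $L$-spectrum of $\chi_tF$ lies in the interior of $[k,(1+\varepsilon)k]$, where $k=e^t-2$. If $h$ is continuous and supported in this interval, then $h(L)$ is a function of the heat kernel and so lies in $C^*(G)$. The inequality $h(L)(D-v(k))h(L)\ge0$ holds in $\lambda$, and hence in every tempered representation. Thus $\mathcal E(\chi_tF)\ge v(k)\|\chi_tF\|^2$, and the lemma follows. ∎

### 3.2. Localization in Space

**Lemma 3.2.** *Let $R$ be sufficiently large.*

*(a) There is a positivity preserving isometry $F\mapsto(F_y)_{y\in AN}$ from $L^2(G)$ to $L^2(AN;L^2(G))$ such that each $F_y$ is supported in $B_R$. It satisfies $\int\|e^{\pm L}F_y\|^2dy\le C\|e^{\pm L}F\|^2$ and, for $g\in B_{R_0}$,*
$$\Big|\int\langle\lambda(g)F_y,F'_y\rangle\,dy-\langle\lambda(g)F,F'\rangle\Big|\le CR^{-2}\|F\|\|F'\|.$$

*(b) There is a norm preserving map $f\mapsto f^\sharp\ge0$, defined on non-negative functions supported in $B_R$, such that $\|e^Lf^\sharp\|\le e^{CR}\|f\|$ and $\langle\lambda(g)f^\sharp,f'^\sharp\rangle\ge\langle\lambda(g)f,f'\rangle$ for all $g$.*

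*Proof.* (a) The left Haar measure on $AN$ is $da\,dn$. Let $\phi_1,\phi_2$ be non-negative bump functions on $\mathfrak a$ and $N$. Let $t=cR$ and $b=\exp(tY_0)$, with $Y_0$ fixed and deep in the positive chamber. Define a left $K$-invariant function on $G$ by
$$\phi(an)=\mathrm{const}\cdot\phi_1(t^{-1}\log a)\,\phi_2(b^{-1}nb),$$
normalized in $L^2(AN)$. For small $c$ it is supported in $B_R$. Its left derivatives along $\mathfrak a$ have norm $O(1/R)$. Those along $\mathfrak n$ are exponentially small, because $\mathrm{Ad}(b^{-1}a^{-1})$ contracts $\mathfrak n$ for $a$ in the support.

Hence $\chi(x)=\phi(x\,\cdot)$ is a real unit vector of $L^2(AN)$ whose left derivatives in $x$ have norm $O(1/R)$. In particular $\langle\chi(g^{-1}x),\chi(x)\rangle=1-O(R^{-2})$ for $g\in B_{R_0}$.

Put $F_y(x)=\phi(x)F(xy^{-1})$. Up to right translations this is the map $F\mapsto F\otimes\chi$, which gives the isometry and the displayed estimate. The bound for $e^L$ follows from the Leibniz rule. The same bound for the adjoint map gives the bound for $e^{-L}$ by duality.

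(b) Take a bump function $\beta$ on $B_1$ of unit $L^2$-norm, and put $f^\sharp(x)=\|\beta(x^{-1}\cdot)f\|$. Then $\|f^\sharp\|=\|f\|$ and $\|\nabla f^\sharp\|\le C\|f\|$, and $f^\sharp$ is supported in $B_{R+1}$. The last claim follows from the Cauchy–Schwarz inequality. ∎

### 3.3. Wave Packets

**Lemma 3.3.** *Let $k$ and $R$ be large, with $R\le\varepsilon k$. There are $\xi\in\mathfrak g^*$ and a unit vector $f\in L^2(G)$ supported in $B_{R+1}$ such that*
$$\mathcal E(f)\le1.01\,v(k)+CR^{-2},\qquad\|e^Lf\|\le e^{(1+C\varepsilon)k},$$
$$\|\nabla f-i\xi f\|\le e^{(1/2+C\varepsilon)k},\qquad|\xi|=e^{(1+O(\varepsilon))k}.$$

*Proof.* Take $F$ as in the definition of $v(k)$ with $\mathcal E(F)\le v(k)+R^{-2}$, and apply Lemma 3.2(a). Let $\beta_k$ be a fixed bump function on $\mathfrak g$, rescaled to radius $e^{-k/2}$ and to unit $L^2$-norm. Put
$$F_{y,\xi}(x)=(2\pi)^{-d/2}\int_{\mathfrak g}\beta_k(Y)F_y(x\exp Y)e^{-i\xi(Y)}\,dY.$$
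The map $F_y\mapsto(F_{y,\xi})_\xi$ is an isometry that commutes with $\lambda$. So the integrals over $(y,\xi)$ of $\mathcal E(F_{y,\xi})$ and of $\|e^{\pm L}F_{y,\xi}\|^2$ are at most $v(k)+CR^{-2}$ and $Ce^{\pm2k+2\varepsilon k}$, respectively.

The right derivative in $x$ and the derivative in $Y$ of $F_y(x\exp Y)$ differ by $O(|Y|\,|\nabla F_y(x\exp Y)|)$. Integration by parts and Plancherel's formula give
$$\iint\|\nabla F_{y,\xi}-i\xi F_{y,\xi}\|^2\,dy\,d\xi\le C\int\big(e^k\|F_y\|^2+e^{-k}\|\nabla F_y\|^2\big)dy\le e^{(1+C\varepsilon)k}.$$

Choose $(y,\xi)$ at random with density $\|F_{y,\xi}\|^2$, and let $f=F_{y,\xi}/\|F_{y,\xi}\|$. Since $\mathcal E\ge0$, Markov's inequality gives the energy bound with probability at least $1/101$. The bounds
$$\|e^{\pm L}f\|\le e^{\pm k+C\varepsilon k},\qquad\|\nabla f-i\xi f\|\le e^{(1/2+C\varepsilon)k}$$
fail with exponentially small probability. Fix a point where all of them hold. As $\|e^Lf\|\,\|e^{-L}f\|\ge1$, we get $\|\nabla f\|=e^{(1+O(\varepsilon))k}$. Hence $|\xi|$ has the same size. ∎

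For such $f$ and all $Z\in\mathfrak g$, we have
$$\|f(\cdot\exp Z)-e^{i\xi(Z)}f\|\le|Z|\,e^{(1/2+C\varepsilon)k}.\tag{3.2}$$
Let $\mathfrak b\subset\mathfrak g$ be the ball of radius $e^{-0.45k}$ with normalized Lebesgue measure. Define $\vec f(x)\in L^2(\mathfrak b)$ by $\vec f(x)(Z)=f(x\exp Z)$. Then $\langle\lambda(g)\vec f,\vec f\rangle=\langle\lambda(g)f,f\rangle$ for all $g$.

**Lemma 3.4.** *There is $\Theta\in L^2(G)$, supported in $B_{R+2}$ and with $\|\Theta\|\le e^{-k/25}$, such that for almost every $x\in G$ and all $z\in L^2(\mathfrak b)$,*
$$\mathbb E_{Y\in\mathfrak b}\,|\langle\vec f(x\exp Y),z\rangle|\le\Theta(x)|z|.$$

*Proof.* For $Y,Z\in\mathfrak b$ we have $\exp Y\exp Z=\exp(Y+Z)\exp\big(\tfrac12[Y,Z]+O(e^{-1.35k})\big)$. By (3.2),
$$\big\|f(\cdot\exp Y\exp Z)-e^{i\xi([Y,Z])/2}f(\cdot\exp(Y+Z))\big\|\le e^{-k/4}.$$
Put $h_x(Z)=1_{2\mathfrak b}(Z)f(x\exp Z)$ and $T_Yh(Z)=e^{i\xi([Y,Z])/2}h(Y+Z)$. We may thus replace $\vec f(x\exp Y)$ by $T_Yh_x$, at the cost of adding a function of norm at most $e^{-k/4}$ to $\Theta$.

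The operators $T_Y$ form a projective unitary representation of the vector space $\mathfrak g$ on $L^2(\mathfrak g)$, with commutator form $\xi([\cdot,\cdot])$. Since $[\mathfrak g,\mathfrak g]=\mathfrak g$, there are orthonormal $Y_1,Y_2$ with $|\xi([Y_1,Y_2])|\ge c|\xi|$. The Stone–von Neumann theorem and the Moyal identity give, for every $Y'$,
$$\iint|\langle T_{Y'+t_1Y_1+t_2Y_2}h,z\rangle|^2\,dt_1dt_2\le C|\xi|^{-1}|h|^2|z|^2.$$
Averaging over $Y'$ orthogonal to $Y_1$ and $Y_2$, we obtain
$$\mathbb E_{Y\in\mathfrak b}|\langle T_Yh_x,z\rangle|^2\le Ce^{0.9k}|\xi|^{-1}|h_x|^2|z|^2.$$
With the normalization of $\mathfrak b$ we have $\int|h_x|^2dx=2^d$. Since $e^{0.9k}|\xi|^{-1}\le e^{-(0.1-C\varepsilon)k}$, the lemma follows. ∎

## 4. Proof of the Local Limit Theorem

**Theorem 4.1.** *Let $\mu_1$ be symmetric, compactly supported and non-degenerate. Suppose that $\mu=\mu_1^{*2}$ satisfies $\liminf_{k\to\infty}k^\alpha v(k)>0$ for some $\alpha\in[0,2)$. Then $\mu_1$ satisfies the local limit theorem, with error $O_f(n^{-1})$ for smooth $f$. If $\alpha=0$, then $\mu_1$ also satisfies condition (ii) of Theorem 1.2.*

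We keep these assumptions throughout the section. The measure $\mu$ is non-degenerate because $G$ is connected. We write $\|F\|_*=\|F\|_{-\alpha/2}$.

### 4.1. Weighted Estimates

By Lemma 3.1, every tempered representation satisfies
$$\mathcal E(F)\ge c\|F\|_*^2-C\|F\|_{-1}^2.\tag{4.1}$$
For $s\ge0$ and $M\ge1$, let $\chi(m)=(1+m)^s(1+m/M)^{-s-2}$. The right side of (3.1) is then at most $C_s\|\chi F\|_{-1}^2$. Apply (4.1) to $\chi F$. Since $\alpha<2$, the error terms at high frequencies are absorbed, and we get, uniformly in $M$,
$$\operatorname{Re}\langle DF,\chi^2F\rangle\ge c\|\chi F\|_*^2-C_s\|F\|_{-1}^2.\tag{4.2}$$

We have $\rho_r(\Delta)=\rho_0(\Delta)+|r|^2$. For $|r|\le1$ we therefore use the projections $E_m$ of $\rho_0$, which have finite rank, for all the $\rho_r$. The estimates (2.2), (4.1) and (4.2) remain valid. We write $D_r$ and $\mathcal E_r$ for $D$ and $\mathcal E$ in $\rho_r$.

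**Lemma 4.2.** *Let $s_0=8\ell+4$, $T\ge1$ and $F_t=e^{-tD}F$. Suppose that*
$$\mathcal E(F_t)\ge cT^{-1/2}\|F_t\|_{-1}^2-CT^{-2\ell-1}\|F\|^2\qquad\text{for }0\le t\le T.$$
*Then $\|F_T\|\le C'T^{-\ell}\|F\|_{s_0}$.*

*Proof.* By (4.2), $\frac d{dt}\|\chi F_t\|^2\le C\|F\|^2$. Letting $M\to\infty$ gives $\|F_t\|_{s_0}^2\le CT\|F\|_{s_0}^2$. Splitting the frequencies at $T^{1/8}$, we find
$$\|F_t\|^2\le T^{1/4}\|F_t\|_{-1}^2+CT^{-2\ell}\|F\|_{s_0}^2.$$
Therefore $\frac d{dt}\|F_t\|^2\le-cT^{-3/4}\|F_t\|^2+CT^{-2\ell-3/4}\|F\|_{s_0}^2$. Integrating proves the claim. ∎

**Lemma 4.3.** *Let $F_i$ be vectors in tempered representations with $\|F_i\|_*=1$ and $\mathcal E(F_i)\to0$. There are vectors $\tilde F_i$ in the same representations such that, for large $i$,*
$$c\le\|\tilde F_i\|\le\|\tilde F_i\|_1\le C,\qquad\mathcal E(\tilde F_i)\to0,\qquad\|\tilde F_i-F_i\|_{-2}\to0.$$

*Proof.* Put $\tilde F_i=\sum_m(1+m/M_i)^{-4}E_mF_i$. We have $\|DF_i\|\to0$. With $s=2$ we also have $\|\chi^2F_i\|\le C_M$. So if $M_i\to\infty$ slowly enough, (4.2) gives $\|\tilde F_i\|_1\le C$, and (3.1) gives
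$$\mathcal E(\tilde F_i)\le o(1)+CM_i^{-2}\|\tilde F_i\|^2\to0.$$
Also $\|\tilde F_i-F_i\|_{-2}\le4/M_i$. Finally, $\|F_i\|_{-1}\ge c$ by (4.1), and interpolation with $\|F_i\|_*=1$ gives $\|F_i\|_{-2}\ge c$. This yields the lower bound. ∎

### 4.2. The Ground State

**Proposition 4.4.**

*(a) The number $\sigma$ is a simple eigenvalue of $S_0$. It has a unit eigenvector $\eta>0$, and $\|\eta\|_s<\infty$ for all $s$.*

*(b) If a tempered representation $\pi$ does not weakly contain $\rho_0$, then $\mathcal E(F)\ge c_\pi\|F\|_*^2$ for all $F$.*

*(c) For small $r$ and all $F\in L^2(\Omega)$, we have $\mathcal E_r(F)+|\langle F,\eta\rangle|^2\ge c\|F\|_*^2$.*

*Proof.* Consider any sequence as in Lemma 4.3, and let $\phi_i$ be the normalized matrix coefficient of $\tilde F_i$. The bound on $\|\tilde F_i\|_1$ makes the $\phi_i$ equicontinuous. Along a subsequence they converge locally uniformly to a function $\phi$, and $\int\phi\,d\mu^{*n}=\sigma^n$ for all $n$.

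By temperedness and Herz's majorization principle [Her70], there are unit vectors $\varphi_i\ge0$ in $L^2(\Omega)$ such that
$$|\phi_i(g)|\le\langle\rho_0(g)\varphi_i,\varphi_i\rangle+o(1)$$
locally uniformly. For $g\in K$ near the identity, this is the Kolmogorov–Riesz compactness condition. So a subsequence of $\varphi_i$ converges to a unit vector $\eta\ge0$.

Put $\psi(g)=\langle\rho_0(g)\eta,\eta\rangle$. Then $|\phi|\le\psi$ and $\int\psi\,d\mu^{*n}\le\sigma^n$. Hence $S_0\eta=\sigma\eta$, and $\phi=\psi$ on every $\operatorname{supp}\mu^{*n}$. By non-degeneracy, $\phi=\psi$ on $G$. Since $\rho_0$ is irreducible, this proves (b) by contradiction.

For (a) we need one such sequence. Apply both parts of Lemma 3.2 to a non-negative vector of $L^2(G)$ with very small energy, choosing a suitable $y$ in between. This gives a unit vector $f$ with $\mathcal E(f)\le CR^{-2}$ and $\|e^Lf\|\le e^{CR}$. Then $\|f\|_*^2\ge cR^{-\alpha}$, so $\mathcal E(f)/\|f\|_*^2\to0$ as $R\to\infty$. Thus $\eta$ exists.

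Let $Z$ be the zero set of a non-negative non-zero $\sigma$-eigenvector $\eta'$. The continuous function $\langle\rho_0(g)\eta',1_Z\rangle$ vanishes on every $\operatorname{supp}\mu^{*n}$, and hence on $G$. Integrating over $K$ shows that $Z$ is null. If $\eta'$ is any real $\sigma$-eigenvector, then so are $|\eta'|\pm\eta'$, and therefore $\eta'$ has constant sign. So the eigenvalue is simple. The regularity of $\eta$ follows from (4.2) with $M\to\infty$.

If (c) fails, there are $r_i\to0$ and $F_i$ as in Lemma 4.3 with $\langle F_i,\eta\rangle\to0$. The $\tilde F_i$ are precompact in $L^2(\Omega)$, so a subsequence converges to a non-zero multiple of $\eta$. But $\langle\tilde F_i,\eta\rangle\to0$ because $\|\eta\|_2<\infty$, where $\|\cdot\|_2$ is the weighted norm of Section 2.1. This is a contradiction. ∎

Part (b) applies whenever $\pi$ annihilates a bi-$K$-invariant Schwartz function whose spherical transform is non-zero at $0$. In particular it applies to $\rho_r$ for $r\ne0$, and to $\bigoplus_{|r|\ge1}\rho_r$.

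### 4.3. Small Spectral Parameters

The top of the spectrum of $S_r$ need not be isolated, so we use approximate eigenvectors.

**Proposition 4.5.** *There are $r_0>0$, a smooth family of unit vectors $\eta_r$ with $\eta_0=\eta$, and a smooth function $a(r)=Q(r)+O(|r|^3)$ with $Q$ a positive definite quadratic form, such that for $|r|\le r_0$ and $T\ge1$,*
$$\big\|e^{-TD_r}F-e^{-Ta(r)}\langle F,\eta_r\rangle\eta_r\big\|\le CT^{-\ell}\|F\|_{s_0}.$$

*Proof.* *Step 1: construction.* Let $\mathcal S$ be the space of vectors in $L^2(\Omega)$ for which all the norms $\|\cdot\|_s$ are finite. The $r$-derivatives of $\rho_r(g)$ differ from $\rho_r(g)$ by smooth multipliers, so they satisfy (2.2). Hence $r\mapsto D_r$ is smooth in the operator norm of each $\|\cdot\|_s$.

Let $h\in\mathcal S$ be orthogonal to $\eta$, and put $F=(D_0+t)^{-1}h$ with $t>0$. Proposition 4.4(c) gives $c\|F\|_*^2\le\mathcal E_0(F)\le\|h\|_1\|F\|_*$. Then (4.2) bounds every $\|F\|_s$ uniformly in $t$. A weak limit as $t\to0$ solves $D_0F=h$ in $\mathcal S$.

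The eigenvalue equation for $D_r$ can therefore be solved as a formal power series in $r$. At each order, the coefficient of the eigenvalue is chosen to make the right side orthogonal to $\eta$. Truncate the eigenvector at order $j=4\ell+8$, normalize it, and call it $\eta_r$. With $a(r)=\mathcal E_r(\eta_r)$, we obtain
$$\|(D_r-a(r))\eta_r\|_1\le C|r|^j.\tag{4.3}$$
Since $a\ge0$ and $a(0)=0$, we have $a=Q+O(|r|^3)$ with $Q\ge0$.

*Step 2: $Q$ is definite.* Suppose that $Q(r)=0$ for some $r$ with $|r|=1$. Put
$$F_m=|\eta_{r/m}|\,\big(\eta_{r/m}/|\eta_{r/m}|\big)^m.$$
For any $F$, the difference $\mathcal E_r(F)-\mathcal E_0(|F|)$ is the integral of $1-\cos\theta$ against a positive weight that depends only on $|F|$. Here $\theta(g,\omega)=\arg F(g^{-1}\omega)-\arg F(\omega)-r(\mathsf h(g^{-1},\omega))$. Since $1-\cos m\theta\le m^2(1-\cos\theta)$ and $\mathcal E_0\ge0$, we get
$$\mathcal E_r(F_m)\le m^2a(r/m)\to0.$$
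On the other hand, $F_m\to\eta e^{i\operatorname{Im}\zeta/\eta}$ in $L^2(\Omega)$, where $\zeta=\frac d{dt}\eta_{tr}|_{t=0}$. This contradicts Proposition 4.4(b) for $\rho_r$.

*Step 3: decay.* After decreasing $r_0$, we have $a(r)\ge c|r|^2$, and Proposition 4.4(c) gives
$$\mathcal E_r(F)+2|\langle F,\eta_r\rangle|^2\ge c\|F\|_{-1}^2.\tag{4.4}$$

Suppose that $|r|\le T^{-1/4}$. By (4.3), $\|e^{-tD_r}\eta_r-e^{-ta(r)}\eta_r\|\le CT^{-\ell-1}$ for $t\le T$. So if $F\perp\eta_r$, then $|\langle F_t,\eta_r\rangle|\le CT^{-\ell-1}\|F\|$. Now (4.4) and Lemma 4.2 apply to $F$, and the claim follows by decomposing a general vector along $\eta_r$.

Suppose that $|r|\ge T^{-1/4}$. The Cauchy–Schwarz inequality for $\mathcal E_r$, together with (4.3), gives
$$a(r)|\langle F,\eta_r\rangle|\le\sqrt{a(r)\mathcal E_r(F)}+C|r|^j\|F\|_{-1}.$$
Inserting this in (4.4) yields $\mathcal E_r(F)\ge c|r|^2\|F\|_{-1}^2$ for all $F$, provided $r_0$ is small. Lemma 4.2 applies again, and $e^{-Ta(r)}\le e^{-c\sqrt T}$. ∎

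### 4.4. Proof of Theorem 4.1

Let $f\in C_c^\infty(G)$. By the Plancherel theorem [Kna86], $L^2(G)$ is the sum of the part carried by the $\rho_r$ with $|r|\le r_0$ and an invariant complement. Proposition 4.4(b) and Lemma 4.2 apply to the complement.

On the first part, apply Proposition 4.5 to the columns of the Hilbert–Schmidt operator $\rho_r(f)$. Their $\|\cdot\|_{s_0}$-norms are square summable, uniformly in $r$, because $\rho_r((1+\Delta)f)$ is also Hilbert–Schmidt. We obtain
$$\langle e^{-TD}f,f\rangle=\int_{|r|\le r_0}e^{-Ta(r)}\|\rho_r(f)^*\eta_r\|^2\,d\nu_{\mathrm{sph}}(r)+O_f(T^{-\ell}).$$

Near $0$, the density of the spherical Plancherel measure $\nu_{\mathrm{sph}}$ is a positive smooth function times the product of the squares of the positive indivisible roots. We substitute $r\mapsto r/\sqrt T$ and expand. The term of relative order $T^{-1/2}$ is odd in $r$ and integrates to zero. Since $\ell\ge3$, this gives
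$$\langle e^{-TD}f,f\rangle=T^{-\ell/2}\big(c_1\|\rho_0(f)^*\eta\|^2+O_f(T^{-1})\big)$$
with $c_1>0$ independent of $f$.

For $x\in[0,1]$ we have $|(1-x)^n-e^{-nx}|\le Cn^{-1}e^{-nx/2}$. Applying this to $D/\sigma$, with $\psi(g)=\langle\rho_0(g)\eta,\eta\rangle$, we find
$$\frac{n^{\ell/2}}{\sigma^n}\int f*f^*\,d\mu^{*n}=c_1\sigma^{\ell/2}\int(f*f^*)\,\psi\,dm_G+O_f(n^{-1}).$$
By polarization and the Dixmier–Malliavin theorem [DM78], the functions $f*f^*$ span $C_c^\infty(G)$. This proves the local limit theorem for $\mu$ and smooth test functions. Positivity extends it to $C_c(G)$.

The vector $\rho_0(\mu_1)\eta$ is a non-negative $\sigma$-eigenvector of $\rho_0(\mu)$ of norm $\sqrt\sigma$. So it equals $\sqrt\sigma\,\eta$, and $\mu_1*\psi=\psi*\mu_1=\sqrt\sigma\,\psi$. The odd powers of $\mu_1$ are then handled by applying the result to $g\mapsto\int f(g'g)\,d\mu_1(g')$.

Finally, let $\alpha=0$. The form $\|\cdot\|_{-1}^2$ is compact on $L^2(\Omega)$, so (4.1) shows that $\rho_0(\mu_1)$ is quasicompact. Proposition 4.4(b) for $\bigoplus_{|r|\ge1}\rho_r$ gives the other half of (ii). ∎

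## 5. Spectral Gap at High Frequencies

### 5.1. Non-Concentration Near Subgroups

In Sections 5.1 and 5.2, $\mu$ is also algebraic, non-degenerate and supercritical. The letters $\mathfrak w,\mathfrak w'$ denote proper non-zero subspaces of $\mathfrak g$ of equal dimension. The group acts on them through $\mathrm{Ad}$, and $\operatorname{dist}$ is a Riemannian distance on the Grassmannian.

**Lemma 5.1.** *There is $C_1$ such that, for all $m\ge1$ and all $\mathfrak w$, the set*
$$W=\{g\in B_1\cap\operatorname{supp}\mu^{*m}:\operatorname{dist}(g\mathfrak w,\mathfrak w)\le e^{-C_1m}\}$$
*lies in a proper algebraic subgroup.*

*Proof.* Let $\mathcal A'$ be the unital algebra generated by $\mathrm{Ad}(W)$. If $\mathcal A'\ne\mathcal A$, then $\{g:\mathrm{Ad}(g)\in\mathcal A'\}$ is the required subgroup. Otherwise $\mathcal A$ has a basis consisting of products of at most $d^2$ elements of $\mathrm{Ad}(W)$.

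Fix another basis $(b_i)$ of $\mathcal A$ in the adjoint image of the group generated by $\operatorname{supp}\mu$. By Cramer's rule, the coordinates of the $b_i$ in the first basis lie in a fixed number field and have logarithmic height $O(m)$. So they are bounded by $e^{Cm}$.

If $P$ is the orthogonal projection onto $\mathfrak w$, it follows that $\|(1-P)b_iP\|\le Ce^{(C-C_1)m}$ for all $i$. But $\mathrm{Ad}$ is irreducible, so by compactness $\max_i\|(1-P)b_iP\|\ge c$. This is a contradiction for large $C_1$. ∎

**Lemma 5.2.** *There is $\kappa>0$ such that, for all $n\ge1$, all $\varrho\ge e^{-n}$ and all $\mathfrak w,\mathfrak w'$,*
$$\mu^{*n}\{g\in B_2:\operatorname{dist}(g\mathfrak w,\mathfrak w')\le\varrho\}\le C\sigma^n\varrho^\kappa.$$

*Proof.* Fix $\tau_1\in(\tau,\sigma)$, a small $t>0$ and a large $C_2$. Put $m=\lfloor C_2^{-1}\log(1/\varrho)\rfloor$, so that $m\le n$. By (2.1) we may assume that $m$ is large. Write $g=g_2g_1$, where $g_1$ and $g_2$ are independent with laws $\mu^{*m}$ and $\mu^{*(n-m)}$. Let $S=\lambda(\mu)$.

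We use the Carne–Varopoulos inequality [Car85] for the self-adjoint operator $S$. It says that if $S^jf$ vanishes on a set $Y$ for all $j<J$, then $\|1_YS^mf\|\le2\sigma^me^{-J^2/2m}\|f\|$. Taking $Y=G\setminus B_{tm-1}$, we obtain
$$\mathbb P(g\in B_2,\ |g_1|>tm)\le C\langle S^{n-m}1_YS^m1_{B_1},1_{B_3}\rangle\le C\sigma^ne^{-ct^2m}.$$

If $|g_1|\le tm$ and $g\in B_2$, then $g_2\in B_{tm+2}$. By (2.1), the latter event has probability at most $Ce^{Ctm}\sigma^{n-m}$. Given such a $g_2$, the element $g_1$ must lie in
$$V=\{g_1\in B_{tm}:\operatorname{dist}(g_1\mathfrak w,g_2^{-1}\mathfrak w')\le Ce^{Ctm}\varrho\}.$$
Cover $B_{tm}$ by $Ce^{Ctm}$ left translates of $B_{1/2}$. By the Cauchy–Schwarz inequality and the symmetry of $\mu$,
$$\mu^{*m}(V)^2\le Ce^{Ctm}\mu^{*2m}(V^{-1}V\cap B_1).$$
Elements of $V^{-1}V$ move $\mathfrak w$ by at most $Ce^{Ctm}\varrho\le e^{-2C_1m}$. By Lemma 5.1 and the definition of $\tau$, we get $\mu^{*2m}(V^{-1}V\cap B_1)\le C\tau_1^{2m}$.

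The total probability is therefore at most $C\sigma^n\big(e^{-ct^2m}+e^{Ctm}(\tau_1/\sigma)^m\big)$. For small $t$ this proves the lemma. ∎

### 5.2. The Gap for Algebraic Measures

Let $P_\delta$ be the normalized indicator of the $\delta$-ball, and $H^{(\varrho)}$ the $\varrho$-neighbourhood of $H$. We use the following special case of the flattening lemma.

**Theorem 5.3** ([BISG17, Lemma 4.1]). *Given $\alpha_0,\kappa>0$, there is $\gamma>0$ such that the following holds for every compact subset of $\mathrm{Ad}(G)$ and all small enough $\delta$. Let $\vartheta$ be a symmetric probability measure on that compact set. Suppose that $\|\vartheta*P_\delta\|_{L^2}\ge\delta^{-\alpha_0}$, and that $(\vartheta*\vartheta)(H^{(\varrho)})\le\delta^{-\gamma}\varrho^\kappa$ for all $\varrho\ge\delta$ and all proper closed connected subgroups $H$. Then*
$$\|\vartheta*\vartheta*P_\delta\|_{L^2}\le\delta^\gamma\|\vartheta*P_\delta\|_{L^2}.$$

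**Proposition 5.4.** *We have $\liminf_{k\to\infty}v(k)>0$.*

*Proof.* Fix a large $R$, let $k$ be large in terms of $R$, and take $f$ from Lemma 3.3. Put $\phi(g)=\langle\lambda(g)f,f\rangle$. By Lemma 3.4,
$$\int|\phi|\,dm_G\le\iint|\langle\vec f(y),\vec f(x)\rangle|\,dy\,dx\le C_Re^{-k/25}.$$
Since $|\phi|\le1$, we get $\|\phi\|_{L^2}\le C_Re^{-k/50}$.

Set $n=\lceil k\rceil$ and $\delta=e^{-2k}$. Let $\gamma$ be given by Theorem 5.3 for $\alpha_0=1/200$ and the $\kappa$ of Lemma 5.2. Split the restriction of $\sigma^{-n}\mu^{*n}$ to $B_{2R+2}$ into $C_R$ pieces $\theta$, each supported in a left translate of $B_1$. We claim that
$$\|\lambda(\theta)f\|\le C_Re^{-ck},\quad\text{with $c$ independent of }R.\tag{5.1}$$

The measure $\check\theta*\theta$ is dominated by $\sigma^{-2n}\mu^{*2n}|_{B_2}$, so it has bounded mass. If its mass is at most $\delta^{\gamma/2}$, then (5.1) is clear. Otherwise let $\vartheta$ be its normalization, and put $\vartheta_j=\vartheta^{*2^j}$.

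We check the hypothesis of Theorem 5.3 for the image of $\vartheta_j$ in $\mathrm{Ad}(G)$, for $j\le\lceil d/\gamma\rceil$. Given $H$, let $\mathfrak w$ be its Lie algebra, or any line if $H$ is trivial. If $g\in B_2$, $g'$ is bounded and $g'g\in H^{(\varrho)}$, then $\operatorname{dist}(g\mathfrak w,g'^{-1}\mathfrak w)\le C\varrho$. Conditioning on all factors but the last and using Lemma 5.2, we get
$$(\vartheta_j*\vartheta_j)(H^{(\varrho)})\le C\delta^{-\gamma/2}\varrho^\kappa\le\delta^{-\gamma}\varrho^\kappa\qquad(\varrho\ge\delta).$$
Since $\|\vartheta*P_\delta\|_{L^2}\le C\delta^{-d/2}$, some $j\le\lceil d/\gamma\rceil$ satisfies $\|\vartheta_j*P_\delta\|_{L^2}\le Ce^{k/100}$. The same bound holds on $G$, as the center is finite.

We have $\|\lambda(P_\delta)f-f\|\le C\delta\|e^Lf\|\le e^{-k/2}$, and $\lambda(\vartheta)$ is a positive semidefinite operator. Hence
$$\langle\lambda(\vartheta)f,f\rangle^{2^j}\le\langle\lambda(\vartheta_j)f,f\rangle\le\|\vartheta_j*P_\delta\|_{L^2}\|\phi\|_{L^2}+e^{-k/2}\le C_Re^{-k/100}.$$
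This proves (5.1).

The function $\phi$ is supported in $B_{2R+2}$. By Jensen's inequality and (5.1),
$$(1-\mathcal E(f)/\sigma)^n\le\sigma^{-n}\langle\lambda(\mu)^nf,f\rangle\le C_Re^{-ck}.$$
Thus $1.01\,v(k)+CR^{-2}\ge\mathcal E(f)\ge c'$ for large $k$, with $c'>0$ independent of $R$. Choosing $R$ large completes the proof. ∎

### 5.3. Propagation of the Gap

We now drop the assumptions of Section 5.1, so that $\mu$ is any square of a symmetric measure with $\operatorname{supp}\mu\subset B_{R_0}$.

**Proposition 5.5.** *There are $k_0$ and $C_0$, depending only on $G$ and $R_0$, such that for $k\ge k_0$,*
$$v(k)\ge0.49\inf_{0.43k\le k'\le0.57k}v(k')-C_0k^{-2}.$$

*Proof.* Take $f$ from Lemma 3.3 with $R=\varepsilon k$. For a vector $z$ in a Hilbert space, put $J(z)=z\otimes\bar z/|z|$, with $J(0)=0$. This map preserves norms and is invariant under $z\mapsto e^{it}z$. It satisfies
$$2\operatorname{Re}\langle z,z'\rangle-|z||z'|\le\langle J(z),J(z')\rangle=\frac{|\langle z,z'\rangle|^2}{|z||z'|}\le|\langle z,z'\rangle|.\tag{5.2}$$
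The first inequality also shows that $J$ is $\sqrt2$-Lipschitz. Let $\Phi=J\circ\vec f$. It is a vector valued function of unit norm supported in $B_{R+2}$.

*Energy.* By (5.2),
$$\langle\lambda(\mu)\Phi,\Phi\rangle\ge2\langle\lambda(\mu)\vec f,\vec f\rangle-\langle\lambda(\mu)|\vec f|,|\vec f|\rangle\ge2\langle\lambda(\mu)f,f\rangle-\sigma.$$
Hence
$$\mathcal E(\Phi)\le2\mathcal E(f)\le2.02\,v(k)+Ck^{-2}.\tag{5.3}$$

*High frequencies.* For $Y\in\mathfrak g$ and $Z\in\mathfrak b$, we have $\exp Y\exp Z=\exp Z\exp Y'$ with $|Y'-Y|\le Ce^{-0.45k}|Y|$. By (3.2),
$$\|\vec f(\cdot\exp Y)-e^{i\xi(Y)}\vec f\|\le|Y|\,e^{(0.55+C\varepsilon)k}.$$
The phase disappears when we apply $J$, so $\|e^L\Phi\|\le e^{(0.55+C\varepsilon)k}$. Therefore $\|1_{(0.56k,\infty)}(L)\Phi\|\le e^{-ck}$.

*Low frequencies.* The function $Y\mapsto\langle\Phi(\cdot\exp Y),\Phi\rangle$ is non-negative. By (5.2) and Lemma 3.4, its average over $\mathfrak b$ is at most $e^{-k/25}$. Let $\mathcal M$ be the self-adjoint operator that averages right translations over $\exp(\mathfrak b/3)$. Its square averages over $\exp\mathfrak b$ with a bounded density, so $\|\mathcal M\Phi\|^2\le Ce^{-k/25}$.

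Put $\Psi=1_{[0,0.44k)}(L)\Phi$. Using the support of $\Phi$, we find
$$\|\Psi\|^2=\langle\mathcal M\Phi,\Psi\rangle+\langle\Phi,(1-\mathcal M)\Psi\rangle\le Ce^{-k/50}+e^{-0.45k}e^{CR}e^{0.44k}\le e^{-ck}.$$

So all but an exponentially small part of $\Phi$ has $L$-spectrum in $[0.44k,0.56k]$. Lemma 3.1 gives
$$\mathcal E(\Phi)\ge(1-e^{-ck})\inf_{0.43k\le k'\le0.57k}v(k')-Ck^{-2}.$$
Comparing this with (5.3) proves the proposition. ∎

**Corollary 5.6.** *Let $k_1\ge\max(k_0,100C_0^2)$. If $v(k)\ge k^{-3/2}$ for all $k\in[k_1,3k_1]$, then the same holds for all $k\ge k_1$.*

*Proof.* Let $k>3k_1$, and suppose that the bound is known on $[k_1,0.57k]$. Since $0.43k>k_1$, Proposition 5.5 gives
$$v(k)\ge0.49\,(0.57k)^{-3/2}-C_0k^{-2}\ge(1.13-0.1)k^{-3/2}.$$
The claim follows by induction. ∎

### 5.4. Proof of Theorems 1.2 and 1.3

From now on $\mu$ is no longer assumed to be a square.

*Proof of Theorem 1.2.* Assume (i). Then $\mu^{*2}$ is supercritical, because $\tau(\mu^{*2})\le\tau(\mu)^2$ and $\sigma(\mu^{*2})=\sigma(\mu)^2$. Proposition 5.4 and Theorem 4.1 with $\alpha=0$ give (ii) and the local limit theorem.

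For the converse, let $\sigma'$ be the larger of $\sup_{|r|\ge1}\|S_r\|$ and the essential spectral radius of $S_0$. We show that $\tau\le\sigma'$.

Let $H$ be a proper algebraic subgroup. If $H$ is reductive, then by Mostow's theorem $H^\circ$ has a proper totally geodesic orbit in $X$. Otherwise, by the Borel–Tits theorem, $H$ lies in a proper parabolic subgroup. In both cases $H$ has an orbit $Hy$ of measure zero in a space $Y\in\{X,\Omega\}$.

Let $U_j$ be balls shrinking to $y$, and put $V_j=(H\cap B_1)U_j$ and $V_j'=(H\cap B_2)U_j$. Then $|V_j|\to0$. Also $|V_j'|\le C|V_j|$ uniformly in $H$, because boundedly many left translates of $H\cap B_1$ by elements of $H\cap B_2$ cover $H\cap B_2$.

Let $\pi$ be the Koopman representation on $L^2(Y)$, and put $f_j=|V_j|^{-1/2}1_{V_j}$. As $hV_j\subset V_j'$ for $h\in H\cap B_1$, we have
$$\mu^{*n}(H\cap B_1)\le C|V_j|^{-1}\langle\pi(\mu)^n1_{V_j},1_{V_j'}\rangle\le C\|\pi(\mu)^nf_j\|.$$
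We claim that $\limsup_j\|\pi(\mu)^nf_j\|\le\sigma'^{\,n}$. For $Y=\Omega$ this holds because $S_0$ is self-adjoint and $f_j\to0$ weakly. For $Y=X$ we have $\|\rho_r(f_j)1\|\le\|f_j\|_{L^1}\to0$, so the Plancherel mass of $f_j$ on $\{|r|\le1\}$ tends to zero, which gives the claim. Hence $\tau\le\sigma'$. ∎

*Proof of Theorem 1.3.* Choose $R_0$ so that the squares of all measures in question are supported in $B_{R_0}$. By Proposition 5.4, there is $k_1$ as in Corollary 5.6 such that the gap of $\mu^{*2}$ satisfies $v(k)\ge2k^{-3/2}$ on $[k_1,3k_1]$.

The norm $\sigma$ is weakly lower semicontinuous, since it is a supremum of continuous functions of the measure. For unit vectors with $L$-spectrum in $[0,4k_1]$, the functions $g\mapsto\langle\lambda(g)F,F\rangle$ are uniformly Lipschitz. Hence the square of every measure close enough to $\mu$ satisfies $v(k)\ge k^{-3/2}$ on $[k_1,3k_1]$. Now apply Corollary 5.6 and Theorem 4.1 with $\alpha=3/2$. ∎

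## 6. Density of Supercritical Measures

We use the following two results, stated here for our group $G$.

**Theorem 6.1** ([Glu11, Theorem 1.2]). *Every injective homomorphism $F_q\to G$ with non-discrete image is a limit of non-injective homomorphisms.*

**Theorem 6.2** ([BB25, Theorem 1.1]). *There is $\epsilon_G>0$ with the following property. Let $\Gamma<G$ be countable, let $H$ be a proper algebraic subgroup of $G$, and let $E\subset\Gamma$ be a finite set that generates a Zariski dense subgroup. Then every unit vector $z\in\ell^2(\Gamma/\Gamma\cap H)$ satisfies $\max_{g\in E}|gz-z|\ge\epsilon_G$.*

### 6.1. Breaking a Relation

**Proposition 6.3.** *Suppose that $\mathbf g^0\in G^q$ satisfies a non-trivial relation. Then $\mu_{\mathbf g}$ is supercritical for all $\mathbf g$ in an open dense subset of a neighbourhood of $\mathbf g^0$.*

*Proof.* *Step 1: a generic set of relators.* Let $\mathcal N\ne\{1\}$ be the kernel of $u\mapsto u(\mathbf g^0)$. Almost every tuple is free, so there is a free tuple $\mathbf g^1\in\mathcal D_q$. The image of $\mathcal N$ under $\mathbf g^1$ is an infinite normal subgroup of a dense subgroup, and hence is dense. So there is a finite $E\subset\mathcal N$ such that $\mathrm{Ad}(E(\mathbf g^1))$ spans $\mathcal A$.

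By analyticity, $\mathrm{Ad}(E(\mathbf g))$ spans $\mathcal A$ for all $\mathbf g$ in an open dense subset of $G^q$. Take such a $\mathbf g$ close to $\mathbf g^0$. The closure of $\langle E(\mathbf g)\rangle$ has an ideal as its Lie algebra, so this group is dense or discrete. Its generators are close to the identity. If it were discrete, Zassenhaus's lemma would place it in a connected nilpotent subgroup, contradicting the spanning property. So it is dense.

Let $\Gamma=\langle\mathbf g\rangle$, let $H$ be a proper algebraic subgroup, and let $\pi$ be the representation of $F_q$ on $\mathcal H=\ell^2(\Gamma/\Gamma\cap H)$. On $L^2(G;\mathcal H)$ consider
$$T=\sum_u\nu(u)\,\lambda(u(\mathbf g))\otimes\pi(u),\qquad T^0=\sum_u\nu(u)\,\lambda(u(\mathbf g^0))\otimes\pi(u).$$
Testing $T^n$ against $1_{B_1}\otimes\delta_H$ and $1_{B_2}\otimes\delta_H$ gives $\mu_{\mathbf g}^{*n}(H\cap B_1)\le C\|T\|^n$. Thus $\tau(\mu_{\mathbf g})\le\sup_H\|T\|$. Put $\mu^0=\mu_{\mathbf g^0}$ and $\sigma^0=\sigma(\mu^0)$.

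*Step 2: there is $c>0$, independent of $\mathbf g$ and $H$, with $\langle T^0F,F\rangle\le\sigma^0-c$ for all unit vectors $F$.* In this step $F_q$ acts on $G$ through $\mathbf g^0$. Write $F=f\zeta$ with $f=|F|$ and $|\zeta|=1$, and put
$$d_u(x)=|\pi(u)\zeta(u^{-1}x)-\zeta(x)|\le2.$$
Then
$$t:=\sigma^0-\langle T^0F,F\rangle=\big(\sigma^0-\langle\lambda(\mu^0)f,f\rangle\big)+\frac12\sum_u\nu(u)\int f\cdot\lambda(u)f\cdot d_u^2\,dm_G.$$
Both terms on the right are non-negative. In particular $\|\lambda(\mu^0)f-\sigma^0f\|^2\le2t$.

For $u\in\operatorname{supp}\nu$ we have $\nu(u)\lambda(u^{-1})f\le\lambda(\mu^0)f$. Hence $f\le C\lambda(u)f+e_u$, where $e_u\ge0$ and $\|e_u\|\le C\sqrt t$. It follows that $\|fd_u\|^2\le C\sqrt t$. Moreover $d_{uu'}\le d_u+\lambda(u)d_{u'}$ for every $u'\in F_q$, and so
$$\|fd_{uu'}\|\le\|fd_u\|+C\|fd_{u'}\|+C\sqrt t.$$
By induction on the word length, $\|fd_u\|\le C_ut^{1/4}$ for every $u\in F_q$.

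The elements of $E$ act trivially on $G$. So Theorem 6.2 gives $\max_{u\in E}d_u(x)\ge\epsilon_G$ for every $x$. Therefore $t\ge c$.

*Step 3: passing from $T^0$ to $T$.* The operator $T$ is self-adjoint and preserves positivity, so its norm is approached by $\langle TF,F\rangle$ with $F\ge0$. Apply Lemma 3.2(a) to each coordinate of such an $F$, choose a suitable $y$, and then apply Lemma 3.2(b) to each coordinate. We obtain a unit vector $F$ with
$$\langle TF,F\rangle\ge\|T\|-CR^{-2},\qquad\|e^LF\|\le e^{CR}.$$
The second bound gives $\|(T-T^0)F\|\le Ce^{CR}\operatorname{dist}(\mathbf g,\mathbf g^0)$. Choose $R$ large, and then $\mathbf g$ close to $\mathbf g^0$. By Step 2, $\|T\|\le\sigma^0-c/2$ for every $H$.

By lower semicontinuity, $\sigma(\mu_{\mathbf g})>\sigma^0-c/2$ for $\mathbf g$ near $\mathbf g^0$. Hence $\tau(\mu_{\mathbf g})<\sigma(\mu_{\mathbf g})$. ∎

### 6.2. Proof of Theorem 1.1 and the Corollaries

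*Proof of Theorem 1.1.* Let $\mathcal U$ be the interior of the set of $\mathbf g\in\mathcal D_q$ for which $\mu_{\mathbf g}$ satisfies the local limit theorem. By Theorem 1.3, it contains every $\mathbf g\in\mathcal D_q$ for which $\mu_{\mathbf g}$ is algebraic and supercritical.

The set $\mathcal D_q$ is open [Glu11, Proposition 2.1]. By Theorem 6.1, every non-empty open subset of $\mathcal D_q$ contains a tuple that satisfies a relation. By Proposition 6.3, it therefore contains a non-empty open set of supercritical tuples. Algebraic tuples are dense in $G^q$, because $\mathfrak g$ has a basis with rational structure constants. So every non-empty open subset of $\mathcal D_q$ meets $\mathcal U$. ∎

*Proof of Corollary 1.4.* Proper algebraic subgroups $H$ of $\mathrm{SL}_2(\mathbb R)$ are virtually solvable, so $\Gamma\cap H$ is amenable. Hence
$$\mu^{*n}(H)\le\|\lambda_{\Gamma/\Gamma\cap H}(\mu)\|^n\le\|\lambda_\Gamma(\mu)\|^n.$$
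Conversely, $\tau\ge\limsup\mu^{*n}(e)^{1/n}=\|\lambda_\Gamma(\mu)\|$. So $\tau=\|\lambda_\Gamma(\mu)\|$.

If $\sigma>\tau$, Theorem 1.2 applies. If $\sigma=\tau$ and $\Gamma$ is hyperbolic, then $\mu^{*2n}(e)\sim c\,\sigma^{2n}n^{-3/2}$ with $c>0$, by [Gou14, Theorem 1.1]. Since $\ell=3$, any limit in (1.1) would have an atom at the identity. So (1.1) fails. ∎

*Proof of Corollary 1.5.* Let $\Gamma$ be generated by $\operatorname{supp}\mu$. Theorem 6.2 with $E=\operatorname{supp}\mu$ gives $\|\lambda_{\Gamma/\Gamma\cap H}(\mu)\|\le1-p_0\epsilon_G^2/2$ for every proper algebraic subgroup $H$. Thus $\tau\le1-p_0\epsilon_G^2/2$. On the other hand, $\sigma\ge\inf_{g\in U}\langle\rho_0(g)1,1\rangle$, which tends to $1$ as $U$ shrinks. ∎

## References

[BB25] O. Becker, E. Breuillard, *Uniform spectral gaps, non-abelian Littlewood–Offord and anti-concentration for random walks*, arXiv:2512.15364.

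[BdS16] Y. Benoist, N. de Saxcé, *A spectral gap theorem in simple Lie groups*, Invent. Math. 205 (2016).

[BG08] J. Bourgain, A. Gamburd, *On the spectral gap for finitely-generated subgroups of SU(2)*, Invent. Math. 171 (2008).

[BISG17] R. Boutonnet, A. Ioana, A. Salehi Golsefidy, *Local spectral gap in simple Lie groups and applications*, Invent. Math. 208 (2017).

[Bou81] P. Bougerol, *Théorème central limite local sur certains groupes de Lie*, Ann. Sci. École Norm. Sup. 14 (1981).

[Bou12] J. Bourgain, *Finitely supported measures on $SL_2(\mathbb R)$ which are absolutely continuous at infinity*, Lecture Notes in Math. 2050 (2012).

[BQ18] Y. Benoist, J.-F. Quint, *On the regularity of stationary measures*, Israel J. Math. 226 (2018).

[Car85] T. K. Carne, *A transmutation formula for Markov chains*, Bull. Sci. Math. 109 (1985).

[CFKS87] H. Cycon, R. Froese, W. Kirsch, B. Simon, *Schrödinger Operators*, Springer, 1987.

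[DM78] J. Dixmier, P. Malliavin, *Factorisations de fonctions et de vecteurs indéfiniment différentiables*, Bull. Sci. Math. 102 (1978).

[Dol02] D. Dolgopyat, *On mixing properties of compact group extensions of hyperbolic systems*, Israel J. Math. 130 (2002).

[dS15] N. de Saxcé, *A product theorem in simple Lie groups*, Geom. Funct. Anal. 25 (2015).

[Fol89] G. Folland, *Harmonic Analysis in Phase Space*, Princeton University Press, 1989.

[Glu11] A. Glutsyuk, *Instability of nondiscrete free subgroups in Lie groups*, Transform. Groups 16 (2011), arXiv:math/0409556.

[Gou14] S. Gouëzel, *Local limit theorem for symmetric random walks in Gromov-hyperbolic groups*, J. Amer. Math. Soc. 27 (2014).

[Her70] C. Herz, *Sur le phénomène de Kunze–Stein*, C. R. Acad. Sci. Paris 271 (1970).

[IK40] K. Itô, Y. Kawada, *On the probability distribution on a compact group*, Proc. Phys.-Math. Soc. Japan 22 (1940).

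[Kes59] H. Kesten, *Symmetric random walks on groups*, Trans. Amer. Math. Soc. 92 (1959).

[Kna86] A. Knapp, *Representation Theory of Semisimple Groups*, Princeton University Press, 1986.

[Kog22] C. Kogler, *Local limit theorem for random walks on symmetric spaces*, arXiv:2211.11128.

[Lal93] S. Lalley, *Finite range random walk on free groups and homogeneous trees*, Ann. Probab. 21 (1993).

[MY26] S. Machado, Y. Yifrach, *Local spectral gap and the Stuck–Zimmer conjecture*, arXiv:2609.39424.

[Sto65] C. Stone, *A local limit theorem for nonlattice multi-dimensional distribution functions*, Ann. Math. Stat. 36 (1965).

[Var13] P. Varjú, *Random walks in compact groups*, Doc. Math. 18 (2013).

[Var15] P. Varjú, *Random walks in Euclidean space*, Ann. of Math. 181 (2015).
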